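\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\rank}{rank}

\title{Slice Cables of Two-Bridge Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nontrivial cable of a two-bridge knot is smoothly slice exactly when it is a $(p,\pm1)$-cable of a ribbon knot. This answers Miyazaki's question, and establishes the slice--ribbon conjecture, for all such cables. We also prove that no nontrivial cable of a small knot with non-square determinant is topologically slice. The main tool is a mod $2$ count of flat $SU(2)$ connections that works on topological 4-manifolds and needs no nondegeneracy hypothesis. It further shows that the $A$-polynomials of all knots in a topological concordance class with non-square determinant share a nontrivial factor.
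\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is \emph{smoothly slice} if it is the boundary of a smooth disk in $B^4$, and \emph{topologically slice} if it is the boundary of a locally flat one. It is \emph{ribbon} if it bounds a smooth disk without local maxima. Fox's \emph{slice--ribbon conjecture} \cite{Fox} predicts that smoothly slice knots are ribbon.

If $K$ is slice or ribbon, then so are its cables $K_{p,\pm1}$. Miyazaki \cite[Question~3]{Miy} asked whether a non-slice knot can have a nontrivial slice cable. He showed that many cables of fibered knots are not ribbon, so each of them either fails to be slice or is a counterexample to Fox's conjecture. The question is hardest for negative amphichiral knots, whose even cables escape the classical obstructions, and recent work has concentrated on one such knot, the figure-eight. In this article we answer the question for every two-bridge knot.

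\begin{thm}\label{thm:main}
Let $K$ be a two-bridge knot and let $p\geq2$. The following are equivalent:
\begin{enumerate}
\item $K_{p,q}$ is smoothly slice;
\item $K_{p,q}$ is ribbon;
\item $q=\pm1$ and $K$ is ribbon.
\end{enumerate}
\end{thm}

Ribbon two-bridge knots were listed by Lisca \cite{Lis}, so this is an explicit classification. The principal step of the proof takes place in the topological category and applies more widely. A knot is \emph{small} if its exterior contains no closed essential surface. Examples are torus knots, two-bridge knots \cite{HT}, and Montesinos knots of length three \cite{Oer}.

\begin{thm}\label{thm:top}
Let $K$ be a connected sum of small knots. If $\det K$ is not a square, then no cable $K_{p,q}$ with $p\geq2$ is topologically slice.
\end{thm}

The figure-eight knot, of determinant $5$, is the first case. Without any smallness assumption we obtain an analogue of the Fox--Milnor condition for the $A$-polynomial $A_K(M,L)$ of \cite{CCGLS}.

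\begin{thm}\label{thm:A}
Let $K$ be any knot whose determinant is not a square. There is an irreducible polynomial in $\C[M,L]$, with $L$ nonconstant on its zero set, which divides the $A$-polynomial of every knot topologically concordant to $K$.
\end{thm}

We do not settle Miyazaki's question for arbitrary knots. Our theorems on cables also concern sliceness only, and do not determine orders in the concordance group.

\subsection{Previous Work}

Cochran, Franklin, Hedden, and Horn \cite{CFHH} showed that if $K_{p,1}$ is slice, then $K$ is slice in a $\Z[1/p]$-homology ball. Together with \cite{Lis}, this gives Theorem~\ref{thm:main} for odd $p$. For even $p$ it cannot suffice, since every amphichiral two-bridge knot is slice in a $\Z[1/2]$-homology ball \cite{Kaw}.

For the figure-eight knot, the odd cables were shown to have infinite smooth order by Hom, Kang, Park, and Stoffregen \cite{HKPS}, and the $(2,1)$-cable by Dai, Kang, Mallick, Park, and Stoffregen \cite{DKMPS}. Kang, Park, and Taniguchi \cite{KPT24,KPT25} then treated all even cables using real Seiberg--Witten theory; see also \cite{Hak}. Their argument starts from a concordance in $2\mathbb{CP}^2$ found in \cite{ACMPS}, and so it applies to knots that become slice after two prescribed twists. All of these obstructions are smooth. Ribbon concordances of cables are studied in \cite{AR,HP}.

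\subsection{Our contribution}

We use neither a special concordance nor a symmetry of $K$. The proof of Theorem~\ref{thm:main} has three steps.
\begin{itemize}
\item A slice disk for $K_{p,1}$ gives an $\F_2$-homology circle $V$ whose boundary contains the exterior of $K$. For any such $V$, Theorem~\ref{thm:parity} gives a dichotomy. Either the trace of the longitude takes infinitely many values on the $SU(2)$ representations of $\pi_1V$, or the linking form of $K$ satisfies a parity condition. This condition forces $\det K$ to be a square. For two-bridge knots it forces a certain subgroup to be a metabolizer.
\item When $K$ is small, a degree estimate on curves of $SL_2(\C)$ representations excludes the first alternative.
\item When the disk is smooth, the correction terms of the double branched cover of $K$ vanish on the metabolizer. Lisca's analysis of lattices then applies.
\end{itemize}

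The first step draws on several known ideas. Counting flat connections on a homology $T^2\times D^2$ follows Furuta--Ohta \cite{FO} and Echeverria \cite{Ech}. Evaluating such counts mod $2$ by means of the action of $H^1(\,\cdot\,;\Z_2)$ follows Ruberman--Saveliev \cite{RS}, and the fixed points here are the binary dihedral representations of Klassen \cite{Kla}. To avoid a smooth structure, we replace the anti-self-duality equation by the positive part of a finite-dimensional isotropic section. This is the principle behind the virtual classes of Borisov--Joyce \cite{BJ} and Oh--Thomas \cite{OT}, and we implement it with an invertibility argument of Higson--Roe \cite{HR}. Chern--Weil identities for deformations of flat connections are also used to obstruct locally flat disks, in a different way, in \cite{OAI}. The degree estimate in the second step is a case of an inequality of Culler, Gordon, Luecke, and Shalen \cite{CGLS}.

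\subsection*{Notation and conventions}
The exterior of $K\subset S^3$ is $E$, its boundary is $T$, and $\mu,\lambda$ are the meridian and longitude. The cable $K_{p,q}$ has slope $p\lambda+q\mu$, and $\Sigma(K)$ is the double branched cover. We write $R_n$ for the sphere with $n$ holes, and $\T\cong\Q/\Z[1/2]$ for the group of elements of odd order in $\R/\Z$. A subscript $\kappa$ on a coefficient group means that it is twisted by a character $\kappa\colon\pi_1\to\{\pm1\}$. We identify $SU(2)$ with the unit quaternions and its Lie algebra $\g$ with the imaginary quaternions, and we put $U(1)=\{e^{i\theta}\}$.

\section{Some topological computations}

\subsection{Signatures of cables}

\begin{lem}\label{lem:q}
If $p\geq2$ and $K_{p,q}$ is topologically slice, then $q=\pm1$.
\end{lem}

\begin{proof}
By Litherland's formula \cite{Lit}, $\sigma_{T_{p,q}}(\omega)=-\sigma_K(\omega^p)$ for all but finitely many $\omega\in S^1$. So the set of jumps of $\sigma_{T_{p,q}}$ is invariant under multiplication by $p$-th roots of unity. If $|q|\geq2$, there is a jump at $e^{2\pi i/pq}$, which is a simple root of the Alexander polynomial of $T_{p,q}$. Choose $k$ with $p\mid 1+kq$. Then there is also a jump at $e^{2\pi i(1+kq)/pq}$. This is a $q$-th root of unity, so it is not a root of that polynomial, a contradiction.
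\end{proof}

After replacing $K$ by its mirror image if necessary, we need only consider $q=1$.

\subsection{A filling from a slice disk for $K_{p,1}$}

\begin{defn}
A \emph{filling} of $K$ is a compact oriented topological 4-manifold $V$ with $E\subset\partial V$ and $H_*(V,E;\F_2)=0$.
\end{defn}

\begin{prop}\label{prop:V}
Suppose that $K_{p,1}$ is topologically slice, and write $p=Nr$ with $N$ a power of $2$ and $r$ odd. Then $K$ has a filling $V$ with
\[
\partial V=(R_N\times S^1)\cup E_1\cup\dots\cup E_N .
\]
Here $E_1=E,E_2,\dots,E_N$ are identically oriented copies of $E$, the boundary circles of $R_N\times\{\mathrm{pt}\}$ are the longitudes $\lambda_i$, and $h=\{\mathrm{pt}\}\times S^1$ is $\mu_i\lambda_i^{p}$ on $\partial E_i$. If $K_{p,1}$ is smoothly slice, then $V$ is smooth.
\end{prop}

\begin{proof}
Let $W$ be the exterior of the disk and $\phi\colon\pi_1W\to\Z$ the abelianization. Then $\partial W=E\cup S$, where $S$ is the cable space filled along the longitude of $K_{p,1}$. That longitude has distance $p$ from the regular fiber $h=\mu\lambda^p$. Hence $S$ is Seifert fibered over a disk with two singular fibers of order $p$.

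Since $\phi(h)=\phi(\mu)=p$ and $\phi(\lambda)=0$, the class $\phi|_S$ defines a fibration with monodromy of order $p$. Its fiber is a $p$-fold cyclic cover of the disk, totally branched at two points, with $p$ boundary circles parallel to $\lambda$. Its Euler characteristic is $2-p$. So the fiber is $R_p$, and the monodromy is a rotation of the sphere that permutes the holes freely.

The $N$-fold cyclic cover $W_N$ is an $\F_2$-homology circle, by the transfer sequence. Its boundary consists of $N$ copies of $E$ and the mapping torus $S_N$ of a rotation of $R_p$ of order $r$. Each $\mu_i$ generates $H_1(W_N;\F_2)$, because $\phi(\mu)/N=r$ is odd.

The base of $S_N$ is $R_N$ with two cone points of order $r$. Let $S_0\subset S_N$ be the preimage of a disk containing both. Then $S_0$ is the mapping torus of a rotation of $R_r$. Its complement is $R_{N+1}\times S^1$, with $R_{N+1}\times\{\mathrm{pt}\}$ lying in a fiber surface. The rotation of $R_r$ extends to $B^3$. Let $V_0$ be the mapping torus of this extension, so that $\partial V_0=S_0\cup(D^2\times S^1)$. As $r$ is odd, $S_0\to V_0$ is an $\F_2$-homology equivalence. Thus $V=W_N\cup_{S_0}V_0$ has the required properties.
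\end{proof}

\subsection{Linking forms and Gauss sums}

Let $V$ be any filling of $K$, and write $\partial V=E\cup(T\times[0,1])\cup E'$. By duality $H_*(V,E';\F_2)=0$. So each of $V,E,E'$ is an $\F_2$-homology circle generated by $\mu$. Let $\epsilon$ be the character of $\pi_1V$ with $\epsilon(\mu)=-1$.

For $Y=V,E,E'$, the groups $H_*(Y,\mu;\Z_\epsilon)$ are finite of odd order, since they vanish with $\F_2$ coefficients. The circle $\mu$ and the torus $T$ are acyclic with coefficients in $\Z[1/2]_\epsilon$. Hence the Bockstein is an isomorphism of finite groups
\[
\beta\colon D(Y):=H^1(Y;\T_\epsilon)\longrightarrow H^2(Y;\Z[1/2]_\epsilon),
\]
and
\[
b(x,y)=\langle x\cup\beta y,[E,T]\rangle\in\T
\]
is a nonsingular symmetric form on $D(E)$. Passing to the double cover identifies $D(E)$ with $H^1(\Sigma(K);\R/\Z)$, and $2b$ with the linking form up to sign. In particular $|D(E)|=\det K$. Define
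\[
P=\operatorname{im}\big(D(V)\to D(E)\big).
\]

\begin{lem}\label{lem:P}
An element $x\in D(E)$ lies in $P^\perp$ if and only if some class in $D(V)$ restricts to $x$ on $E$ and to $0$ on $E'$. In particular $P^\perp\subset P$.
\end{lem}

\begin{proof}
We have an orthogonal sum $D(\partial V)=D(E)\oplus D(E')$. Let $I$ be the image of $D(V)$ in it. By duality, $I$ is the annihilator of the image of $H^2(V;\Z[1/2]_\epsilon)=\beta D(V)$. That is, $I=I^\perp$. Now $x\in P^\perp$ if and only if $(x,0)\in I^\perp$.
\end{proof}

For $c\in\T$, put $n(c)=\#\{x\in P: b(x,x)=c\}$.

\begin{lem}\label{lem:gauss}
Suppose that $4$ divides $n(c)$ for every $c\neq0$. Then $\det K$ is a square. If moreover $D(E)$ is cyclic, then $P=P^\perp$.
\end{lem}

\begin{proof}
Let $G=\sum_{x\in P}e^{2\pi i\,b(x,x)}$. This is $|P^\perp|$ times the Gauss sum of the nonsingular form on $P/P^\perp$. A nonsingular form of odd order is an orthogonal sum of cyclic ones \cite{Wal63}, so the square of its Gauss sum is its order up to sign. Therefore
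\[
G^2=\pm|P^\perp|\,|P|=\pm\det K.
\]
By hypothesis $G\in\Z+4\Z[\zeta]$ for a root of unity $\zeta$. If $G$ were irrational, a Galois automorphism would send $G$ to $-G$, giving $2G\in4\Z[\zeta]$. This is impossible because $G^2$ is odd. So $G\in\Z$ and $\det K=G^2$.

Now suppose that $P/P^\perp$ is cyclic and nontrivial. Let $x_0$ generate a nontrivial Sylow subgroup of it, and put $c=b(x_0,x_0)\neq0$. The solutions of $b(x,x)=c$ in $P/P^\perp$ are the elements $\pm x_0+x'$, where $x'$ lies in the sum of the other Sylow subgroups and $b(x',x')=0$. The number of such $x'$ is odd, since the nonzero ones occur in pairs $\pm x'$. Thus $n(c)\equiv2\pmod4$, a contradiction.
\end{proof}

\section{Flat connections on topological fillings}

This section proves the following theorem.

\begin{thm}\label{thm:parity}
Let $V$ be a filling of a knot $K\subset S^3$. Suppose that $\rho\mapsto\tr\rho(\lambda)$ takes only finitely many values on $\Hom(\pi_1V,SU(2))$. Then $4$ divides $n(c)$ for every nonzero $c\in\T$.
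\end{thm}

Fix $V$ and $c$ as in the statement. We will describe a compact set $Z$ of representations which, modulo symmetries, is the zero set of a section of expected dimension one. The level set where the meridian is traceless carries an involution, and $n(c)/2$ has the parity of its number of fixed points.

\subsection{The double and its lattice connections}

Let $X$ be obtained from $V$ and $-V$ by gluing along $E\sqcup E'$. Then $\partial X=T\times S^1$, and we call the last circle $s$. By Mayer--Vietoris,
\begin{equation}\label{eq:X}
H_*(X,\mu\times s;\F_2)=0 .
\end{equation}
So $\chi(X)=0$, the rational intersection form of $X$ vanishes, and homomorphisms from $\pi_1X$ to $\Z_2$ or $\Z_4$ correspond bijectively to their values on $\mu$ and $s$.

Since $X$ has finite homotopy type \cite{Wes}, we may replace $(X,\partial X)$ by a homotopy equivalent finite simplicial pair $(Q,Q_0)$, where $Q_0$ is a triangulated 3-torus. Order the vertices, and let $z$ be a relative simplicial cycle representing the fundamental class. Choose a maximal tree in $Q_0$ and extend it to a maximal tree in $Q$.

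A \emph{lattice connection} $g$ assigns $g_{vw}\in SU(2)$ to each oriented edge, with $g_{wv}=g_{vw}^{-1}$. It is \emph{flat} if $g_{uv}g_{vw}g_{wu}=1$ on every triangle. Near the flat connections we define the curvature
\[
F(g)(uvw)=\log(g_{uv}g_{vw}g_{wu})\in\g .
\]
Let $\cA$ be the set of lattice connections such that:
\begin{itemize}
\item $g=1$ on the tree;
\item $g|_{Q_0}$ is flat and $U(1)$-valued, with holonomy $e^{i\theta}$ around $\mu$ for some $\theta\in(0,\pi)$.
\end{itemize}
This is a manifold of the form $(0,\pi)\times U(1)^2\times SU(2)^a$. Its flat elements are exactly the homomorphisms $\rho\colon\pi_1X\to SU(2)$ with $\rho(\mu)=e^{i\theta}$ and $\theta\in(0,\pi)$.

Let $\cG$ be the group of pairs $(\kappa,u)$, where $\kappa\colon\pi_1X\to\{\pm1\}$ is a character, $u\in(U(1)\cup U(1)j)/\{\pm1\}$, and $u\in U(1)$ precisely when $\kappa(\mu)=1$. It acts on $\cA$: we multiply $g_{vw}$ by the value of $\kappa$ on the loop determined by the edge and the tree, and conjugate by $u$. This changes $F$ by $\Ad u$. The subgroup $\cG_0\cong\Z_2\times U(1)/\{\pm1\}$ defined by $\kappa(\mu)=1$ preserves $\theta$. The other elements send $\theta$ to $\pi-\theta$.

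Let $\widetilde M$ be the double cover of the zero-surgery on $K$. If $\rho(\lambda)=1$, then $\rho|_{\pi_1E}$ induces a representation of $\pi_1\widetilde M$. Let $\cs(\rho)\in\R/\Z$ be its Chern--Simons invariant. We use two standard facts \cite{CS}. First, $\cs$ is locally constant. Second, with a suitable sign convention, a representation into a circle subgroup with holonomy class $\xi\in H^1(\widetilde M;\R/\Z)$ has
\begin{equation}\label{eq:cs}
\cs=\langle\xi\cup\beta\xi,[\widetilde M]\rangle .
\end{equation}
In particular $\cs(\rho)=0$ if $\rho|_{\pi_1E}$ is abelian, since $\xi$ then lifts to a real class. Define
\[
Z=\{\rho\in\cA\text{ flat}:\ \rho(\lambda)=1,\ \cs(\rho)=2c\}.
\]

\begin{lem}\label{lem:Z}
The set $Z$ is compact, $\cG$-invariant, and open in the set of flat elements of $\cA$. Its elements are nonabelian, and $\cG_0$ acts freely on it.
\end{lem}

\begin{proof}
Invariance holds because every $\kappa$ is trivial on $\lambda$ and on $\pi_1\widetilde M$. Openness follows from the hypothesis on $\tr\rho(\lambda)$ and the local constancy of $\cs$. The elements are nonabelian because $2c\neq0$.

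A limit of elements of $Z$ with $\theta\in\{0,\pi\}$ would have $\rho(\mu)=\pm1$. Since $\mu$ normally generates $\pi_1E$, the limit would be central on $\pi_1E$ and have $\cs=0$. So there is no such limit, and $Z$ is compact.

If $(\kappa,u)\in\cG_0$ fixes $\rho$, then $\kappa(s)=1$, because $u$ commutes with $\rho(s)\in U(1)$. So $\kappa$ is trivial. Then $u=\pm1$, as $\rho$ is nonabelian.
\end{proof}

\subsection{The deformation complex}

Let $g\in Z$. A simplicial cochain with coefficients in the adjoint local system is recorded by its value at the first vertex of each simplex. The cochain groups $C^*(Q;\g)$ are then independent of $g$, although the differential $d$ is not. The meridian rotates the plane spanned by $j$ and $k$ nontrivially, so $H^*(Q_0;\g)=H^*(T^3;\R i)$.

Choose spaces of cocycles $B^k\subset C^k(Q_0;\R i)$ as follows: $B^0$ consists of the constants; $B^1$ consists of the cocycles vanishing on the tree and on $\mu$; $B^2$ is a line representing the product of a basis of $B^1$; and $B^k=0$ for $k\geq3$. Then $B^*$ injects into $H^*(Q_0;\g)$, and its image is its own annihilator under the cup product pairing. Put
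\[
C^k=\{a\in C^k(Q;\g): a|_{Q_0}\in B^k\}.
\]
This is a complex of Euler characteristic $3\chi(X,\partial X)+(1-2+1)=0$. We give it a fixed inner product $(\,,)$ that is invariant under the action of $\cG$ by $\Ad u$.

Right translation identifies the tangent space to the level set of $\theta$ at $g$ with the elements of $C^1$ that vanish on the tree. The derivative of $F$ is then $d$. Dividing this tangent space by the direction of the $U(1)$-orbit gives $C^1/dC^0$.

Let $\mathsf W$ be the Whitney map from cochains to piecewise smooth forms with values in the flat adjoint bundle \cite{Whi}. It is a chain map, and it takes cup products to wedge products in cohomology. For cochains of complementary degree set
\[
\langle a,a'\rangle=\int_z\mathsf Wa\wedge\mathsf Wa' ,
\]
using the invariant inner product on $\g$. This pairing is graded symmetric. On $C^*$ it satisfies Stokes' formula with no boundary term, since $B^*$ is self-annihilating. In particular,
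\begin{equation}\label{eq:stokes}
\langle da,f\rangle=\langle a,df\rangle\qquad(a\in C^1,\ f\in C^2).
\end{equation}
The induced pairing on $H^*(C)$ is perfect. Indeed, it maps the exact sequence relating $H^*(Q,Q_0;\g)$, $H^*(C)$, $B^*$ to the dual of the exact sequence relating $H^*(C)$, $H^*(Q;\g)$, $H^*(Q_0;\g)/B^*$. Poincar\'e--Lefschetz duality and the five lemma then apply.

As $g$ is nonabelian, $H^0(C)=0$, and so $H^k(C)=0$ for $k\geq4$. Consequently
\[
J^1=(dC^0)^\perp\subset C^1,\qquad J^2=C^2,\qquad J^3=\ker d\subset C^3
\]
are $\cG$-vector bundles over $Z$. They form a complex with the same cohomology as $C^*$. Let $\sigma(g)$ be the signature of $\langle\,,\rangle$ on $H^2(C)$. We call $f\in C^2$ an \emph{isotropic cocycle} at $g$ if $df=0$ and $\langle f,f\rangle=0$.

\begin{lem}\label{lem:iso}
Suppose that non-flat elements $g_n\in\cA$ converge to $g\in Z$ and that $F(g_n)/|F(g_n)|\to f$. Then $f$ is an isotropic cocycle at $g$.
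\end{lem}

\begin{proof}
Let $g'\in\cA$ be near $g$, with curvature $F$. Since $F$ vanishes on $Q_0$, it lies in $C^2$. On a simplex $\Delta$ with first vertex $v_0$, change gauge so that $g'_{v_0w}=1$ for all $w$. Then $g'_{vw}=\exp a_{vw}$ with $a=O(|F|)$. In this gauge $F|_\Delta=\delta a+O(|F|^2)$, where $\delta$ is the untwisted coboundary. It follows that $df=0$.

To prove isotropy, we turn $g'$ into a connection and apply Chern--Weil theory. For $x\in Q$ with barycentric coordinates $x_v$, consider the block matrix $e(x)=(x_vg'_{vw})$ acting on $\bigoplus_v\C^2$. Here $g'_{vv}=1$, and $g'_{vw}=0$ if $v$ and $w$ are distinct and not adjacent. For $x\in\Delta$, only the rows indexed by $\Delta$ are nonzero. In the gauge above, the $\Delta\times\Delta$ block equals
\[
\xi_0\eta_0+e_1+O(|a|^2),\qquad \xi_0=(x_v)_v,\quad\eta_0=(1,\dots,1),\quad e_1=(x_va_{vw}).
\]
The matrix $\xi_0\eta_0$ is an idempotent of rank two. So the spectral idempotent $\hat e(x)$ of $e(x)$ for the eigenvalues near $1$ is defined. It is continuous on $Q$, and smooth in $(x,g')$ on each simplex. Its image is a bundle with connection $\hat e\circ d$, whose restriction to $\Delta$ depends only on the $\Delta\times\Delta$ block. Let $\Omega$ be the curvature. It vanishes on any simplex on which $g'$ is flat.

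Since $a$ is antisymmetric, $\eta_0e_1\xi_0=0$. So to first order in $a$, the block of $\hat e$ is $\xi\eta$, with $\xi=\xi_0+e_1\xi_0$ and $\eta=\eta_0+\eta_0e_1$. To the same order, the connection form is
\[
\eta\,d\xi=\sum_{v,w}x_va_{vw}\,dx_w=\mathsf Wa .
\]
Hence $\Omega=\mathsf W(\delta a)+O(|F|^2)$ on $\Delta$.

Join $g'$ to $g$ by a short path in $\cA$, and apply Stokes' theorem on $z\times[0,1]$ to the Chern--Weil form of the resulting family. The term over $\partial z\times[0,1]$ vanishes, because every connection in the family is flat on $Q_0$. So does the term at $g$. Therefore $\int_z\tr(\Omega\wedge\Omega)=0$ for $g'$. Take $g'=g_n$, divide by $|F(g_n)|^2$, and pass to the limit. This gives $\langle f,f\rangle=0$.
\end{proof}

\subsection{The obstruction bundle}

\begin{lem}\label{lem:O}
There are a $\cG$-vector bundle $\cO$ over $Z$ and an equivariant bundle map $\Pi\colon C^2\to\cO$ such that:
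\begin{enumerate}
\item $\Pi_gf\neq0$ for every nonzero isotropic cocycle $f$ at $g$;
\item $\rank\cO_g=\dim J^1+\frac12\big(\chi(C)+\sigma(g)\big)$.
\end{enumerate}
If an involution in $\cG$ fixes $g$, then \textup{(2)} holds separately on each of its eigenspaces.
\end{lem}

\begin{proof}
On $J=J^1\oplus J^2\oplus J^3$, define symmetric forms
\[
\mathfrak s\big((a,f,y),(a',f',y')\big)=\langle f,f'\rangle-\langle a,y'\rangle-\langle a',y\rangle,
\]
\[
\mathfrak r_t(v,v')=\mathfrak s(v,v')+t(dv,v')+t(v,dv')\qquad(t>0).
\]
By \eqref{eq:stokes}, $\mathfrak s(dv,v')=-\mathfrak s(v,dv')$, and so $\mathfrak s(v,dv)=0$.

We claim that $\mathfrak r_t$ is nondegenerate. Suppose that $v$ lies in its radical. Then $0=\mathfrak r_t(v,dv)=t|dv|^2$, so $dv=0$. Next, $\mathfrak s(v,v')=\mathfrak r_t(v,v')=0$ for all cocycles $v'$. Since $\mathfrak s$ is perfect on cohomology, $v=dw$ for some $w$. Finally $0=\mathfrak r_t(v,w)=t|v|^2$. This proves the claim.

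The signature of $\mathfrak r_t$ is therefore independent of $t$. The operator $d+d^*$ has symmetric spectrum, and its kernel is the harmonic space. Letting $t\to\infty$ shows that the signature is that of $\mathfrak s$ on the harmonic space, namely $\sigma(g)$.

Let $J^+$ be the positive spectral subspace of $\mathfrak r_1$, and $\pi^+$ the orthogonal projection onto it. If $v\neq0$ and $\mathfrak r_1(v,v)=0$, then $\pi^+v\neq0$. In particular $\pi^+$ is injective on $J^3$. Let $\cO=J^+/\pi^+J^3$, and let $\Pi$ be induced by $\pi^+$. The rank of $\cO$ is $\frac12(\dim J+\sigma)-\dim J^3$, which gives (2). If $f$ is an isotropic cocycle and $y\in J^3$, then $\mathfrak r_1(f-y,f-y)=0$, which gives (1). The whole construction respects the eigenspaces of an involution.
\end{proof}

\subsection{The fixed points}

Let $\iota$ be the involution of $Z/\cG_0$ induced by $\cG/\cG_0$.

\begin{lem}\label{lem:fixed}
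The number of fixed points of $\iota$ is an odd multiple of $n(c)/2$. Suppose that $g\in Z$ represents one of them. Then $\sigma(g)=0$, the stabilizer of $g$ is generated by an involution, and the invariant part of $C^*$ under that involution is acyclic.
\end{lem}

\begin{proof}
There are two characters $\kappa_\pm$ with $\kappa_\pm(\mu)=-1$, distinguished by $\kappa_\pm(s)=\pm1$. Each element of $\cG\smallsetminus\cG_0$ is conjugate under $\cG_0$ to exactly one of the involutions $(\kappa_\pm,j)$. The centralizer of each in $\cG_0$ has order $4$. As $\cG_0$ acts freely, the number of fixed points of $\iota$ is one quarter of the total number of points of $Z$ fixed by $(\kappa_+,j)$ or by $(\kappa_-,j)$.

Let $\kappa=\kappa_\pm$. By \eqref{eq:X}, there is a homomorphism $\rho_\kappa\colon\pi_1X\to\{\pm1,\pm i\}$ with $\rho_\kappa(\mu)=i$ and $\rho_\kappa^2=\kappa$. The flat elements of $\cA$ fixed by $(\kappa,j)$ are exactly the binary dihedral representations
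\[
\rho=e^{2\pi j\psi}\rho_\kappa ,
\]
where $\psi\colon\pi_1X\to(\R/\Z)_\kappa$ is a cocycle with $\psi(\mu)=0$. Every cohomology class contains a unique such cocycle. The torus $\mu\times s$ has twisted homology groups $\Z_2,\Z_2,0$. So \eqref{eq:X} shows that $H_*(X;\R_\kappa)=0$ and that
\[
H^1(X;(\R/\Z)_\kappa)=\Z_2\oplus H^1(X;\T_\kappa),
\]
a finite group. The summand $\Z_2$ restricts trivially to $E$, since $H_1(E;\Z_\epsilon)$ has odd order. Let $x\in D(E)$ be the restriction of $\psi$.

The image of $\rho$ is finite and metabelian. Since $\lambda$ lies in the second derived subgroup of $\pi_1E$, we have $\rho(\lambda)=1$. On $\widetilde M$, the representation takes values in the circle $\{e^{j\varphi}\}$. Its holonomy class is $\tilde x+\eta$, where $\tilde x$ is pulled back from $x$ and $\eta$ is the reduction of a real class. Then $\beta\eta=0$, and $\eta\cup\beta\tilde x=0$ because $\beta\tilde x$ is torsion. By \eqref{eq:cs},
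\[
\cs(\rho)=\langle\tilde x\cup\beta\tilde x,[\widetilde M]\rangle=2b(x,x).
\]
So $\rho\in Z$ if and only if $b(x,x)=c$.

By Mayer--Vietoris,
\[
H^1(X;\T_{\kappa_\pm})=\{(y_1,y_2)\in D(V)^2:\ y_1|_E=y_2|_E,\ y_1|_{E'}=\pm y_2|_{E'}\}.
\]
For $\kappa_+$, restriction to $E$ maps this group onto $P$, with kernel of some odd order $k$. For $\kappa_-$, the class $y_1+y_2$ restricts to $(2x,0)$. By Lemma~\ref{lem:P}, $x\in P^\perp$, and so $b(x,x)=0\neq c$. Thus $\iota$ has $\frac14\cdot2k\,n(c)$ fixed points.

At such a $\rho$, the involution acts on cochains by $\Ad j$. The invariant part of $C^*$ is $C^*(Q,Q_0;\R_\kappa)$. This is acyclic, by duality and the vanishing of $H_*(X;\R_\kappa)$.

It remains to compute $\sigma$. Let $I$ be the image of $H^2(Q,Q_0;\g)$ in $H^2(C)$. Then $I^\perp$ is the kernel of $H^2(C)\to H^2(Q;\g)$, which is contained in $I$ because $B^2$ injects into cohomology. So $\sigma$ is the signature of the form on $I$. This is the signature of $X$ twisted by $\Ad\rho$. Since $\rho(\lambda)=1$, the representation extends over the closed manifold $\widehat X=X\cup(D^2\times T^2)$ in which $\lambda$ bounds a disk. By Novikov additivity, this changes neither the twisted nor the untwisted signature. For a closed topological manifold and a representation with finite image, the twisted signature is the rank times the ordinary signature \cite[\S14B]{Wal99}. Hence $\sigma=3\operatorname{sign}X=0$.
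\end{proof}

\subsection{The count}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
By Lemma~\ref{lem:O}(2), $\sigma$ is locally constant on $Z$. We replace $Z$ by the open and closed invariant subset where $\sigma=0$. By Lemma~\ref{lem:fixed}, no fixed point of $\iota$ is lost. Now $\rank\cO=\dim J^1$.

Regard $\cO$ as a subbundle of the trivial bundle with fiber $C^1\oplus C^2\oplus C^3$. By extending, smoothing, and averaging its projection and the map $\Pi$, we obtain smooth equivariant data on an invariant neighborhood of $Z$. Property (1) of Lemma~\ref{lem:O} persists, since the unit isotropic cocycles over $Z$ form a compact set. Put
\[
\Psi(g)=\Pi_gF(g).
\]
After shrinking the neighborhood, the zero set of $\Psi$ is exactly $Z$. Indeed, $Z$ is open in the flat locus. A sequence of non-flat zeros approaching $Z$ would, by Lemma~\ref{lem:iso}, produce a unit isotropic cocycle in the kernel of $\Pi$.

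We may also assume that $\cG_0$ acts freely on the neighborhood. Let $\cB$ be the quotient. It is a manifold of dimension $\dim J^1+1$, with a submersion $\theta$ and an involution $\iota$ satisfying $\theta\circ\iota=\pi-\theta$. Over $\cB$ we have an equivariant section $\Psi$ of a bundle of rank $\dim J^1$, with compact zero set. All perturbations below are small and compactly supported, so the zero set stays compact.

Consider the level set $\cB_0=\{\theta=\pi/2\}$. It contains the fixed set of $\iota$. At a fixed zero its tangent space is $J^1$. By Lemma~\ref{lem:fixed}, the invariant part of $C^*$ has Euler characteristic and signature zero, and hence so does the anti-invariant part. By Lemma~\ref{lem:O}, each eigenspace of $\iota$ has the same dimension in $J^1$ as in $\cO$.

The derivative of $\Psi$ at a fixed zero is $\Pi\circ d$. On the invariant part of $J^1$, the map $d$ is injective, and its image consists of isotropic cocycles. So $\Pi\circ d$ is an isomorphism between the invariant parts. Near each fixed zero, add a small equivariant term that is linear in the anti-invariant coordinates, chosen to make the derivative an isomorphism on the anti-invariant parts as well. This term vanishes on the fixed set, so the fixed zeros are unchanged, and they are now nondegenerate in $\cB_0$.

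The other zeros in $\cB_0$ form a compact subset of the free locus. A further equivariant perturbation makes them nondegenerate, and they then occur in pairs. Thus the number of zeros in $\cB_0$ has the parity of the number of fixed points of $\iota$ in $Z/\cG_0$.

Finally, extend the perturbation over $\cB$, and make the section transverse to zero without changing it on $\cB_0$. Its zero set is a closed 1-manifold on which $\pi/2$ is a regular value of $\theta$. So it meets $\cB_0$ in an even number of points. By Lemma~\ref{lem:fixed}, $n(c)/2$ is even.
\end{proof}

\section{The computation for cables}

Throughout this section, $p\geq2$ and $V$ is the filling of Proposition~\ref{prop:V}.

\subsection{Computation via Culler--Shalen theory}

Let $\Bbbk$ be the function field of a smooth complex projective curve. For $f\in\Bbbk^\times$, let $\deg f$ be its degree as a map to $\mathbb{CP}^1$. Then $\deg(ff')\leq\deg f+\deg f'$ and $\deg f^n=|n|\deg f$, and $\deg f=0$ exactly when $f$ is constant.

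\begin{lem}\label{lem:deg}
Let $K$ be a connected sum of small knots and let $\rho\colon\pi_1E\to SL_2(\Bbbk)$ be a representation. Suppose that $\mu$ and $\lambda$ have eigenvalues $m,l\in\Bbbk$ on a common eigenvector. If $l$ is nonconstant, then $\deg m\leq\deg l$.
\end{lem}

\begin{proof}
We may assume that $m$ is nonconstant. It suffices to prove that
\begin{equation}\label{eq:val}
v(l^2-1)\geq v(m^2-1)
\end{equation}
at every place $v$ with $v(m^2-1)>0$. Indeed, summing over these places gives $\deg l^2\geq\deg m^2$.

The longitude of a connected sum is the product of the longitudes of the summands. These commute with $\mu$, which has distinct eigenvalues, so $l$ is the product of their eigenvalues. Hence it is enough to prove \eqref{eq:val} for a small knot, allowing $l$ to be constant. If $\rho$ is reducible, then $l=1$ and there is nothing to prove. Assume that it is irreducible.

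Since $m$ is a unit at $v$, the meridian fixes a vertex of the Bruhat--Tits tree of $v$. If $\pi_1E$ fixed no vertex, then $E$ would contain an essential surface that is closed or has boundary slope $\mu$ \cite[\S1.3]{CGLS}. A knot in $S^3$ whose meridian is a boundary slope also has a closed essential surface \cite[Theorem~2.0.3]{CGLS}. So both cases are excluded, and $\rho$ preserves a lattice over the valuation ring. In a suitable basis of this lattice,
\[
\rho(\mu)=\begin{pmatrix}m&a\\0&m^{-1}\end{pmatrix},\qquad
\rho(\lambda)=\begin{pmatrix}l&a'\\0&l^{-1}\end{pmatrix},\qquad
a(l-l^{-1})=a'(m-m^{-1}).
\]
The last equation holds because the matrices commute. If $a$ is a unit, it gives \eqref{eq:val}.

Otherwise $\rho(\mu)$ reduces to $\pm1$ modulo the maximal ideal. Since $\mu$ normally generates $\pi_1E$, so does every element of the image of $\rho$. The image is therefore residually nilpotent. It has cyclic abelianization, so it is abelian. This contradicts irreducibility.
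\end{proof}

\begin{prop}\label{prop:finite}
If $K$ is a connected sum of small knots, then $\tr\rho(\lambda_1)$ takes only finitely many values on $\Hom(\pi_1V,SL_2(\C))$.
\end{prop}

\begin{proof}
Otherwise this function is nonconstant on some irreducible curve in the representation variety. We obtain a function field $\Bbbk$ and a representation $\rho\colon\pi_1V\to SL_2(\Bbbk)$ with $\tr\rho(\lambda_1)\notin\C$. After enlarging $\Bbbk$, we may assume that $\rho(\lambda_1)$ is diagonal, with nonconstant eigenvalue $l_1$. Then $\rho(\mu_1)$ and $\rho(h)$ are diagonal too.

If $\rho(h)=\pm1$, then $m_1l_1^p=\pm1$. So $\deg m_1=p\deg l_1$, contrary to Lemma~\ref{lem:deg}.

If not, the image of $\pi_1(R_N\times S^1)$ is diagonal, because $h$ is central in that group. Let $m_i$ and $l_i$ be the eigenvalues of $\mu_i$ and $\lambda_i$ on the first basis vector. Then
\[
l_1l_2\cdots l_N=1,\qquad m_1l_1^p=m_2l_2^p=\dots=m_Nl_N^p .
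\]
Let $I$ be the set of indices $i$ for which $l_i$ is nonconstant. Choose $i_0\in I$ maximizing $\deg l_i$, and call the maximum $\delta>0$. Since $\prod_{i\in I}l_i$ is constant,
\[
l_{i_0}^{\,p|I|}=\mathrm{const}\cdot\prod_{i\in I}\Big(\frac{l_{i_0}}{l_i}\Big)^p=\mathrm{const}\cdot\prod_{i\in I\smallsetminus\{i_0\}}\frac{m_i}{m_{i_0}} .
\]
By Lemma~\ref{lem:deg}, $\deg m_i\leq\delta$ for all $i\in I$. Therefore $p|I|\delta\leq2(|I|-1)\delta$, which is impossible for $p\geq2$.
\end{proof}

\subsection{Computation via correction terms}

Let $Y=\Sigma(K)$, and let $Y_r$ denote $r$-surgery on the lift of $K$, which is null-homologous. The exterior of the lift is the double cover $\widetilde E$ of $E$, with meridian $\mu^2$ and longitude $\lambda$. An element $x\in D(E)$ defines a flat line bundle on $\widetilde E$ which is trivial on the boundary. So it extends to $Y$ and to each $Y_{1/n}$. Write $d(Y,x)$ and $d(Y_{1/n},x)$ for the correction terms of the spin structures twisted by this bundle.

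On $Y_0$ we only use the self-conjugate $\mathrm{spin}^c$ structure. Its $HF^+$ has two towers, in degrees congruent to $d(Y,0)\pm\frac12$ modulo $2$. Their lowest degrees are denoted $d_{\pm1/2}(Y_0)$.

We recall the following inequality of Ozsv\'ath and Szab\'o \cite[Theorem~9.15]{OS03}. Let $U$ be a smooth negative semidefinite 4-manifold with $b_1(U)=0$ and connected boundary. Let $\mathfrak t$ be a $\mathrm{spin}^c$ structure on $U$ whose restriction to $\partial U$ is torsion, and suppose that $\partial U$ has standard $HF^\infty$. Then
\begin{equation}\label{eq:OS}
c_1(\mathfrak t)^2+b_2^-(U)\leq4d_{\mathrm{bot}}(\partial U,\mathfrak t)+2b_1(\partial U).
\end{equation}
The invariant $d_{\mathrm{bot}}$ equals $d$ on rational homology spheres, and $d_{\mathrm{bot}}(-Y_0)=-d_{1/2}(Y_0)$. Connected sums of these manifolds have standard $HF^\infty$, and $d_{\mathrm{bot}}$ is additive \cite{LR}.

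\begin{prop}\label{prop:d}
Suppose that $V$ is smooth and that $Y$ is an $L$-space. Then $d(Y,x)=0$ for every $x\in P^\perp$.
\end{prop}

\begin{proof}
The double cover $\widetilde V$ is an $\F_2$-homology circle. Its boundary is the union of $R_N\times S^1$ and $N$ copies $\widetilde E_i$ of $\widetilde E$, and the new circle fiber is $h^2=\mu^2\lambda^{2p}$. By Lemma~\ref{lem:P}, there is a flat line bundle $\mathcal L$ on $\widetilde V$ that is given by $x$ on $\widetilde E_1$ and is trivial on the rest of the boundary. It extends over the two manifolds constructed below.

\smallskip\noindent\textbf{Step 1: $d(Y,x)\geq0$.}
Attach a 2-handle to $\widetilde V$ along the fiber, with the product framing. The result is an $\F_2$-homology ball with boundary $\#^NY_{1/2p}$. Twisting its spin structure by $\mathcal L$ gives
\[
d(Y_{1/2p},x)+(N-1)\,d(Y_{1/2p},0)=0 .
\]
Taking $x=0$ first, we conclude that $d(Y_{1/2p},x)=0$ for all $x\in P^\perp$.

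The manifold $Y_{1/n}$ is $+1$-surgery on $n$ parallel copies of the lifted knot, which are null-homologous and have pairwise linking numbers zero. The traces of these surgeries are positive definite with diagonal form. So the inequality for definite cobordisms \cite[\S9]{OS03} gives
\begin{equation}\label{eq:mono}
d(Y,x)\geq d(Y_1,x)\geq d(Y_{1/2p},x)=0 .
\end{equation}

\smallskip\noindent\textbf{Step 2: $d_{1/2}(Y_0)\geq\frac12$.}
We argue as in \cite[Proposition~4.12]{OS03}. Consider the surgery exact sequence
\[
HF^+(Y)\longrightarrow HF^+(Y_0)\longrightarrow HF^+(Y_1),
\]
in the summand corresponding to the spin structure of $Y$. The components involving the torsion $\mathrm{spin}^c$ structure on $Y_0$ each lower degree by $\frac12$. As $Y$ is an $L$-space, the torsion component of the first map lands in degrees congruent to $d(Y,0)-\frac12$ modulo $2$. So the second map is injective on the other tower, and sends it into the tower of $HF^+(Y_1)$. Hence $d_{1/2}(Y_0)-\frac12\geq d(Y_1,0)$, and this is nonnegative by \eqref{eq:mono}.

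\smallskip\noindent\textbf{Step 3: $d(Y,x)\leq0$.}
Return to $\widetilde V$. Attach $D^2\times S^1\times[0,1]$ along a collar $\partial\widetilde E_1\times[0,1]\subset\partial\widetilde V$, so that $\mu_1^2$ bounds a disk. This gives an $\F_2$-homology cobordism, one of whose ends is $Y$. At the other end, attach 2-handles along $\lambda_2,\dots,\lambda_N$, framed by the tori $\partial\widetilde E_i$.

Surgery on an essential curve in a separating torus, with the torus framing, gives the connected sum of the two Dehn fillings along that curve. Also, filling $R_N\times S^1$ along $\mu_1^2,\lambda_2,\dots,\lambda_N$ gives $S^3$. So the other end becomes $\#^{N-1}Y_0$. Remove a neighborhood of an arc joining the two ends, and orient the result $U$ so that
\[
\partial U=-\big(Y\,\#\,(\#^{N-1}Y_0)\big).
\]

We have $H_1(U;\F_2)=0$. The group $H_2(U;\Q)$ is spanned by the capped Seifert surfaces of $\lambda_2,\dots,\lambda_N$, which can be pushed into the boundary. So the intersection form vanishes and $U$ is spin. Apply \eqref{eq:OS} to the spin structure twisted by $\mathcal L$. We obtain
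\[
0\leq-4d(Y,x)-4(N-1)\,d_{1/2}(Y_0)+2(N-1).
\]
By Step 2, $d(Y,x)\leq0$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Suppose that $K_{p,q}$ is topologically slice. By Lemma~\ref{lem:q}, we may assume that $q=1$. By Proposition~\ref{prop:finite}, the filling of Proposition~\ref{prop:V} satisfies the hypothesis of Theorem~\ref{thm:parity}. Lemma~\ref{lem:gauss} then shows that $\det K$ is a square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The zero set of $A_K$ is the one-dimensional part of the Zariski closure of the set of eigenvalue pairs $(m,l)$ of $(\mu,\lambda)$, taken over all $SL_2(\C)$ representations of the knot group. This closure has dimension at most one \cite{CCGLS}.

Suppose that the theorem fails. For each of the finitely many irreducible factors of $A_K$ on which $L$ is nonconstant, choose a knot concordant to $K$ whose $A$-polynomial is not divisible by it. Call these knots $K_1,\dots,K_n$. Stack concordances from $K$ to $K_1$, from $K_1$ to $K_2$, and so on. If $n=0$, take the product concordance. The exterior $V$ of the composite is a filling of $K$. It contains the exterior of every $K_i$, and all the peripheral pairs are simultaneously conjugate in $\pi_1V$.

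Since $\det K$ is not a square, Theorem~\ref{thm:parity} and Lemma~\ref{lem:gauss} give representations of $\pi_1V$ with infinitely many values of $\tr\rho(\lambda)$. The Zariski closure of their eigenvalue pairs contains an irreducible curve on which $L$ is nonconstant. Its defining polynomial divides $A_K$ and every $A_{K_i}$. This contradicts the choice of the $K_i$.
\end{proof}

For the last proof we need two results on lattices. Elkies \cite{Elk} proved that a negative definite unimodular lattice of rank $n$ is diagonal if $\xi^2+n\leq0$ for every characteristic vector $\xi$. For a two-bridge knot $K$, each of $\pm\Sigma(K)$ bounds a canonical negative definite linear plumbing. Lisca \cite[Theorem~1.2 and its proof]{Lis} proved that if the intersection lattices of both plumbings embed in diagonal lattices of the same rank, then $K$ is ribbon.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
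If $K$ is ribbon, then $p$ parallel copies of a ribbon disk, joined by $p-1$ half-twisted bands, form a ribbon disk for $K_{p,\pm1}$. So (3) implies (2), and clearly (2) implies (1).

Assume (1). By Lemma~\ref{lem:q} we have $q=\pm1$, and after mirroring we may take $q=1$. Let $V$ be the smooth filling of Proposition~\ref{prop:V}. The knot $K$ is small \cite{HT}, and $Y=\Sigma(K)$ is a lens space, so $D(E)$ is cyclic. Proposition~\ref{prop:finite}, Theorem~\ref{thm:parity}, and Lemma~\ref{lem:gauss} give $P=P^\perp$. Lens spaces are $L$-spaces, so Proposition~\ref{prop:d} gives
\[
d(\pm Y,x)=0\qquad\text{for all }x\in P .
\]

Let $U$ be the negative definite linear plumbing bounded by $Y$ or by $-Y$, and let $\Lambda$ be its intersection lattice, of rank $n$. Then $H^2(U)=\Lambda^*$ and $H^2(Y)=\Lambda^*/\Lambda$. The subgroup $\beta P$ is a metabolizer for the linking form. So its preimage $\Lambda_P\subset\Lambda^*$ is an integral unimodular lattice containing $\Lambda$.

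Let $\xi$ be a characteristic vector of $\Lambda_P$. It is the first Chern class of a $\mathrm{spin}^c$ structure on $U$, and its restriction to $Y$ lies in $\beta P$. Since $H^2(Y)$ has odd order, the restricted $\mathrm{spin}^c$ structure is the spin structure twisted by some $x\in P$. Thus \eqref{eq:OS} gives $\xi^2+n\leq0$. By Elkies' theorem, $\Lambda_P$ is diagonal. This holds for both orientations of $Y$, so $K$ is ribbon by Lisca's theorem.
\end{proof}

\end{document}
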